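# HyperKähler Manifolds of Maximal Second Betti Number

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A rational curve on a symplectic variety of dimension $2n$ moves in a family of dimension at least $2n-2$. Hu and Yau [HY] used this count to recognize projective spaces inside the exceptional loci of birational contractions. The lines in the base of a Lagrangian fibration form a family of exactly this dimension, and so do the rational curves lying over them. In this paper we use these curves to recognize the ambient manifold itself, up to birational transformation and deformation.

Let $X$ be a hyperKähler manifold of dimension $2n$. That is, $X$ is compact, Kähler and simply connected, and its holomorphic two-forms are spanned by a symplectic form $\sigma$. The known examples with $n\ge2$ have $b_2=7,8,23$ or $24$. The last value occurs only for O'Grady's ten-dimensional manifold OG10.

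**Theorem A.** *A hyperKähler manifold of any dimension with $b_2\ge24$ is deformation equivalent to* OG10.

This determines the largest second Betti number in every dimension.

**Theorem B.** *Every hyperKähler manifold has $b_2\le24$. For $n\ge2$, the maximum of $b_2$ in dimension $2n$ is $23$, except for $n=5$, where it is $24$.*

The proof constructs a cubic fourfold out of $X$.

**Theorem C.** *Let $f:X\to\mathbb P^n$ be a very general projective Lagrangian fibration with $b_2(X)\ge24$. Then $n=5$, and there is a smooth cubic fourfold $Y$ in the dual projective space such that the general fibers of $f$ are the intermediate Jacobians of the hyperplane sections of $Y$.*

The main tool is an inequality for local systems on the plane. Put $d(g)=\operatorname{rk}(g-1)$. For a local system $\mathbb G$, let $\delta(\mathbb G)$ be the sum of the $d(g)$ over its local monodromies on a general line.

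**Proposition D.** *Let $\mathbb G$ be a nontrivial, absolutely irreducible rational local system with finite monodromy on a Zariski open subset of $\mathbb P^2$. Let $\mathbb H$ be the local system $\ell\mapsto IH^1(\ell,\mathbb G)$ on the dual plane. Then*
$$\big(\operatorname{rk}\mathbb G+\dim IH^1(\mathbb P^2,\mathbb G)\big)\big(\delta(\mathbb G)+\delta(\mathbb H)\big)\le\delta(\mathbb G)^2 .$$

The branch curve may have arbitrary singularities. This lets us avoid any classification of singular fibers in codimension two.

We now describe the earlier work. The bound $b_2\le23$ is due to Guan [G] for $n=2$, to Fu–Wang–Wang–Zheng [FWWZ] for $n=3$, and to Fu–Wang–Zheng [FWZ2] for $n\ge10$. For $4\le n\le9$, [FWZ1] gives bounds between $46$ and $85$, and announces $b_2\le24$ for $n=4$. Like [FWZ1, FWZ2], we rely on the recent preprints proving the SYZ conjecture and identifying the base with $\mathbb P^n$ [EM, OA].

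We work in the framework of [FWZ2]. The local system $\mathbb W$, the evaluation maps, the root system and the use of cup products all come from there. The exceptional root systems are the case that paper leaves open. The inverse Radon transform is also proposed in [JS]. Our inequality (3.2) is an analogue of the Beckmann–Song bound [BS], and its proof is related to Kulikov's use of the Hodge index theorem for covers of the plane [K]. The twists in §8 are those of [Mk, AR, DMS].

## 2. Lagrangian fibrations and lines

By the results just quoted, we may and do assume
$$4\le n\le9,\qquad t:=b_2(X)-2\ge22 .$$

Coefficients are rational unless stated otherwise, and Tate twists are omitted. A Hodge structure is called *Tate* if it has type $(p,p)$. A local system on a variety is defined on a dense Zariski open subset, and $IH^i(\mathbb G)$ denotes its intersection cohomology, starting in degree $0$. On a curve we write $H^1$ for $IH^1$. If the curve has genus $\gamma$, and $\mathbb G$ is semisimple with invariants of dimension $j$, then
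$$\dim H^1=(2\gamma-2)\operatorname{rk}\mathbb G+2j+\textstyle\sum_p d(g_p).\tag{2.1}$$

After a deformation, $X$ is projective of Picard number two, carries a Lagrangian fibration $f:X\to\mathbb P^n$, and is very general as such [FWZ1, 2.1; FWZ2, 2.1]. The transcendental part $T\subset H^2(X)$ has dimension $t$ and Hodge group $SO(T)$. Put $\mathbb V=R^1f_*\mathbb Q$ over the locus of smooth fibers.

**Theorem 2.1.** ([FWZ2, 2.2–2.7], [FWZ1, (1.1) and Remark 1.2])

1. *The period map of $\mathbb V$ is generically finite, and its connected monodromy group is $Sp_{2n}$.*
2. *Over a general point of a discriminant component the fiber is reduced. The local monodromy $g$ is either a transvection, or has $d(g)=2$ with eigenvalues $\lambda^{\pm1}$ of order $3$, $4$ or $6$.*
3. *We have $IH^1(\mathbb V)=T$. For a general line $L$, $H^1(L,\mathbb V)=T\oplus W_L$ with $W_L$ Tate. The $W_L$ form a local system $\mathbb W$ with finite monodromy group $G$ and no invariants. If nonzero, $\mathbb W$ is absolutely irreducible, even on the lines of a general plane.*
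4. *With $\rho=\operatorname{rk}\mathbb W$, we have $t+\rho+4n=\delta(\mathbb V)\le12n+12$.*

In particular $\rho\le8n-10$. The paper [FWZ2] has the standing hypothesis $n\ge6$. The proofs of the statements quoted here and in Theorem 4.1 use only $n\ge4$: the dimension enters through $\dim V\ge8$ in its Lemma 2.3 and $\sqrt{2n}>2$ in its Proposition 2.4.

We recall the Radon transform [Br]. Let $\mathcal G$ be a nonconstant, absolutely simple perverse sheaf of geometric origin on a projective space. Its transform is a sum of constant complexes and one nonconstant, absolutely simple $\hat{\mathcal G}$. The following properties are compatible with Hodge structures.

* **(R1)** The operation $\mathcal G\mapsto\hat{\mathcal G}$ is an involution. It identifies the characteristic cycles away from the zero sections.
* **(R2)** Modulo constants, it exchanges restriction to a linear subspace with projection from the dual subspace.
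* **(R3)** On the plane, suppose $\mathcal G$ and $\hat{\mathcal G}$ have full support, with local systems $\mathbb G$ and $\hat{\mathbb G}$. Then $H^1(\ell,\mathbb G)=\hat{\mathbb G}_\ell\oplus IH^1(\mathbb G)$ and $IH^1(\hat{\mathbb G})=IH^2(\mathbb G)$.
* **(R4)** Suppose $\mathcal G$ has full support on $\mathbb P^N$, and its projection from a general point $o$ is $IC(\mathbb G')$ modulo constants. Then $IH^{2j-1}(\mathbb G')=IH^{2j}(\mathbb G)\oplus\mathbb G_o$ for $1\le j<N$.

The last two follow from the decomposition theorem, with the projective bundle formula and the blow-up formula respectively.

For $2\le k\le n$, let $\mathcal F_k$ be the nonconstant part of the transform of $IC(\mathbb V)$ restricted to a general $\mathbb P^k$. Its support lies in no hyperplane, since otherwise $\mathbb V$ would be constant on the lines through a point.

**Lemma 2.2.** *We have $\mathbb W\ne0$, so $\mathcal F_2=IC(\mathbb W)$.*

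*Proof.* Otherwise $\mathcal F_2$ is supported on a curve of degree $e\ge2$. By inversion, $\mathbb V$ plus a constant is a sum of $e$ pieces permuted transitively by monodromy. But $\mathbb V$ remains irreducible under subgroups of finite index, so it occurs in only one piece. ∎

Put $2q=\dim IH^1(\mathbb W)$ on the dual of a general plane $P$. By (R3) and (2.1),
$$2q=\dim IH^2(\mathbb V|_P),\qquad\beta:=\delta(\mathbb W)=2\rho+2n+2q.\tag{2.2}$$

**Lemma 2.3.** *$T$ does not embed in $H^2$ of a smooth projective surface with $p_g=1$. Nor does it embed in $H^1(C,\mathbb U)$, if $\mathbb U$ is a weight one variation of rank two on a curve $C$ and this group has $h^{2,0}=1$.*

*Proof.* By Noether's formula, a minimal surface with $p_g=1$ has $b_2=22-4b_1-K^2\le22$. So its transcendental rank is at most $21$. For the second statement, take the elliptic surface of $\mathbb U$. ∎

**Lemma 2.4.** *Some component of the discriminant is not a hyperplane.*

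*Proof.* Let $L$ be any line and $X_L=f^{-1}(L)$. Since $f$ is flat and $R^if_*\mathcal O=\Omega^i$ [Ma], we have $h^2(X_L,\mathcal O)=1$. By the Fujiki relation, $T$ injects into $H^2(X_L)$. It restricts to zero on every fiber, because all fiber components are Lagrangian.

Let $\mathbb V_L$ be the generic weight one part of $R^1f_*\mathbb Q|_L$. By the Leray spectral sequence, $H^1(L,\mathbb V_L)$ contains $T$ and has $h^{2,0}=1$. Hence $\mathbb V_L$ is nonconstant, and its rank exceeds two by Lemma 2.3.

Suppose the discriminant is an arrangement of hyperplanes. The sheaf $R^1f_*\mathbb Q$ is the sheaf of local invariants of $\mathbb V$, so it is constructible for the flats. On each flat of positive dimension, its weight one part is nonconstant, and so has nontrivial monodromy around some facet. On that facet the rank of the weight one part drops by at least two. Starting from rank $2n$, we reach a line on which it is at most two. This is a contradiction. ∎

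## 3. Local systems on the plane

*Proof of Proposition D.* In this proof, $G$ is the monodromy group of $\mathbb G$, and $W$ is its real fiber with an invariant inner product. Put $\rho=\dim W$, $\beta=\delta(\mathbb G)$ and $2q=\dim IH^1(\mathbb G)$.

*Step 1.* Take the pencil of lines through a general point. For a disc $\mathbb D$ in a general member, define:

* $\mu$, the sum of the $d(g)$ over the punctures in $\mathbb D$;
* $r$, the codimension of the invariants over $\mathbb D$;
* $u$, the rank of $IH^1(\mathbb G)\to H^1(\mathbb D,\mathbb G)$.

The last group has dimension $\mu-r$, so $\epsilon(\mathbb D):=\mu-r-u\ge0$.

Call a point of the branch curve *special* if it is singular or a point of tangency with the pencil. Each member contains at most one special point, the tangencies are simple, and no member is tangent to a branch at a singular point. Let $\mathbb D_p$ be the Milnor disc at a special point $p$. The corresponding variation of $\mathbb H$ factors through $H^1(\mathbb D_p,\mathbb G)$ and kills $IH^1(\mathbb G)$. Hence
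$$\delta(\mathbb H)\le\textstyle\sum_p\epsilon(\mathbb D_p).\tag{3.1}$$

*Step 2.* Blow up the base point, and make a base change of degree $N$ that splits the branch curve into sections $B_i$. Let $\zeta$ be the pullback of the class of a line. Then $B_i^2=B_i\zeta=\zeta^2=N$.

Blow up common points of the sections until they are disjoint. Let $E$ run over the total transforms of the exceptional curves. Each center is a smooth point of a fiber and has a Milnor disc $\mathbb D_E$, with invariants $\mu_E,r_E,u_E$. Let $\tilde S$ be an equivariant resolution of the $G$-cover of the resulting surface. We divide all intersection numbers on $\tilde S$ by $|G|$.

We define divisors on $\tilde S$ whose coefficients are symmetric endomorphisms of $W$.

* $\mathbf B$ is the pullback of the disjoint sections. Each connected component is weighted by the orthogonal projector onto $\operatorname{im}(g-1)$, where $g$ is its inertia.
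* $\mathbf E$ is the pullback of $E$. Each connected component is weighted by the projector onto the sum of the spaces $\operatorname{im}(g-1)$ of the components of $\mathbf B$ that meet it.

The second projector has rank $r_E$, because the meridians in $\mathbb D_E$ generate a normal subgroup of the local fundamental group. Pair such divisors by the trace of the intersection product. The $\mathbf E$ are then mutually orthogonal, and
$$\mathbf B^2=N\beta-\textstyle\sum\mu_E,\qquad\mathbf B\mathbf E=\mu_E,\qquad\mathbf E^2=-r_E .$$

*Step 3.* The $(1,0)$ part of $IH^1(\mathbb G)$ consists of $W_{\mathbb C}$-valued holomorphic one-forms. Choose a basis $\omega_1,\dots,\omega_q$ such that the classes $b_{jk}=i\,\omega_j^T\wedge\bar\omega_k$ satisfy $b_{jk}\zeta=N\delta_{jk}$. Let $\boldsymbol\eta$ be the matrix $i\sum\omega_j\wedge\bar\omega_j^T$ plus its transpose. The two-forms $\omega_j^T\wedge\omega_k$ descend to $\mathbb P^2$ and therefore vanish. Reordering the one-forms gives
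$$\boldsymbol\eta^2=-2\textstyle\sum b_{jk}b_{kj}.$$

Along a branch curve the $\omega_j$ take values in the invariants of the inertia. So $\mathbf B\boldsymbol\eta=0$. Let $b_E$ be the semipositive Hermitian matrix $(b_{jk}E)$. Positivity and the Hodge index theorem give
$$\mathbf E\boldsymbol\eta\le2\operatorname{tr}b_E,\qquad\boldsymbol\eta^2\ge-2qN+2\textstyle\sum_E\operatorname{tr}b_E^2 .$$

A class that vanishes over $\mathbb D_E$ vanishes on a neighborhood of the preimage of $E$. Indeed, off the special fiber it comes from the punctured base disc, and it has no residue. Hence $2\operatorname{rk}b_E\le u_E$.

*Step 4.* For $c_E,\lambda\ge0$, put $\mathbf Z=\mathbf B+\sum c_E\mathbf E-\lambda\boldsymbol\eta$. By Schur's lemma, $\mathbf Z\zeta$ is a scalar matrix. Its trace is $N(\beta-2q\lambda)$. The Hodge index theorem, applied to each entry, gives
$$\mathbf Z^2\le N(\beta-2q\lambda)^2/\rho.$$
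On the other hand, apply $2\lambda^2b^2-4c\lambda b\ge-2c^2$ to the nonzero eigenvalues of the $b_E$. We get
$$\mathbf Z^2\ge N(\beta-2q\lambda^2)+\sum_E\big[(2c_E-1)\mu_E-c_E^2(r_E+u_E)\big].$$

For $c_E=1$ the bracket is $\epsilon(\mathbb D_E)\ge0$. Over a singular point $p$, the sections agree at least to the order of ramification of the base change. So at least $N$ of the $E$ have $\mathbb D_E=\mathbb D_p$.

Over a tangency $p$ there are $N/2$ such $E$, with $\mu=2r$ and $u=0$. For these we take $c_E=2$, and the bracket is $2\epsilon(\mathbb D_p)$. For all other $E$ we take $c_E=1$. By (3.1),
$$\beta+\delta(\mathbb H)\le2q\lambda^2+(\beta-2q\lambda)^2/\rho .$$
Taking $\lambda=\beta/(\rho+2q)$ proves the proposition. ∎

**Corollary 3.1.** *For the fibration $f$ we have $IH^2(\mathbb V)=0$ and*
$$(t+2n)(\rho+2q)\le(\rho+2n)^2.\tag{3.2}$$

*Proof.* Apply Proposition D to $\mathbb W$, using $\delta(\mathbb H)=\delta(\mathbb V)=t+\rho+4n$ and (2.2). This gives (3.2).

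The group $IH^2(\mathbb V)$ is a Hodge substructure of $H^3(X)$. The Looijenga–Lunts–Verbitsky algebra contains the Weil operator [LL], and $\mathfrak{so}(T)$ is the smallest rational subalgebra that does. So $\mathfrak{so}(T)$ acts on $IH^2(\mathbb V)$, with half-integral weights. If this group is nonzero, its dimension is at least $2^{10}$. Weak Lefschetz then gives $2q\ge2^{10}$. Since $\rho+2n\le80$, this contradicts (3.2). ∎

## 4. Rational curves over lines

Let $x\in\mathbb P^n$ be very general. Let $A$ be the abelian variety of translations of $f^{-1}(x)$, and put $V=H^1(A)$ and $m=n-1$. Let $\Sigma\cong\mathbb P^m$ be the space of lines through $x$. Through $\sigma$, its points are the one-forms on $A$ up to scale.

Let $D\to\Sigma$ be the normal $G$-cover that trivializes $\mathbb W$, and let $W$ be the fiber of $\mathbb W$. A vector of $W$ defines sections over lines, which can be evaluated at $x$. We clear denominators without comment.

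**Theorem 4.1.** ([FWZ2, 3.3, 3.4]) *$D$ is irreducible. There are morphisms $e_s:D\to A$, additive and equivariant in $s\in W$, which vary algebraically with $x$ and are nonconstant for $s\ne0$. The map $D/G_s\to A\times\Sigma$ is the normalization of the projectivized conormal variety of $e_s(D)$.*

The *level* of $s$ is $k(s)=\dim e_s(D)$. For a subspace $J\subset W$, let $k(J)$ be the codimension of $\bigcap_{s\in J}\ker de_s$ at a general point.

**Lemma 4.2.** *A general $s\in J$ has level $k(J)$. If a plane $J$ contains three pairwise independent vectors of level $k$, then $k(J)\le3k/2$.*

*Proof.* If $G_s$ fixes $J$, every $e_{s'}$ with $s'\in J$ factors through $D/G_s$. The general fibers of $e_s$ on $D/G_s$ are projective spaces, so $e_{s'}$ is constant on them.

For the second statement, take a nonzero minor of size $k(J)$ of the pencil $de_s$. It is a binary form of degree $k(J)$ with three zeros of order at least $k(J)-k$. ∎

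Let $R^*$ be the image of $H^*(D)$ in the cohomology of a resolution. Its invariants are the polynomials in the hyperplane class $\zeta$ of $\Sigma$, and $(W\otimes R^i)^G\subset IH^i(\mathbb W|_\Sigma)$.

Put $a_s=e_s^*:V\to R^1$ and $\eta_s=e_s^*\theta$, where $\theta$ is the polarization. The $a_s$ form an invariant element $\mathbf a\in W\otimes\operatorname{Hom}(V,R^1)$. By Schur's lemma,
$$\textstyle\int a_s(v)\,a_{s'}(v')\,\zeta^{m-1}=c\,\langle s,s'\rangle\langle v,v'\rangle,\qquad c\ne0.\tag{4.1}$$

**Lemma 4.3.** *Let $O\subset W$ be a finite $G$-stable set.*

1. *An invariant element of $W\otimes\operatorname{Hom}(V,R^{2j-1})$ that is a polynomial in the $\eta_s$ and $a_s$ is a multiple of $\zeta^{j-1}\mathbf a$.*
2. *For every holomorphic three-form $\omega$ on $A$, we have $\sum_{s\in O}s\otimes e_s^*\omega=0$.*
3. *If all vectors of $O$ have level $k\ge1$, then some non-orthogonal $s,s'\in O$ satisfy $k(\langle s,s'\rangle_{\mathbb Q})\ge\min(2k-1,m)$.*
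4. *We have $m\le\rho$.*

*Proof.* By (R4), as $x$ varies, $IH^{2j-1}(\mathbb W|_\Sigma)$ is the sum of $\mathbb V$ and a constant system. Schur's lemma and (4.1) give (1). The primitive part of $\Lambda^3\mathbb V$ maps to zero in this sum, which gives (2).

For (3), write $\mathbf u_j=\sum_Os\otimes\eta_s^{j-1}a_s=c_j\zeta^{j-1}\mathbf a$. Contraction with the inner product and with $\theta$ defines a product $\{\,,\}$, and $\{\mathbf a,\mathbf a\}=c_0\zeta$ with $c_0>0$. Since $\{\mathbf u_j,\mathbf a\}=\sum\eta_s^j$, we have $c_j>0$ for $j\le k$. Hence $\{\mathbf u_i,\mathbf u_j\}\ne0$ whenever $i,j\le k$ and $i+j-1\le m$.

This product is a sum, over non-orthogonal pairs, of classes of degree $2(i+j-1)$ pulled back by $(e_s,e_{s'})$. So one of these maps has image of dimension at least $i+j-1$.

For (4), fix a one-form $\xi\ne0$ on $A$ and an orthonormal basis $w_j$ of $W_{\mathbb R}$. The class $\sum a_{w_j}(\xi)\,a_{w_j}(\bar\xi)$ is a nonzero multiple of $\zeta$, and its $(\rho+1)$-st power vanishes. ∎

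For $g\in G$, let $\operatorname{ind}(g)$ be $|O|$ minus the number of $g$-orbits in $O$. Let $\operatorname{orb}(g)$ be the number of $g$-orbits in $O\cap\operatorname{im}(g-1)$.

**Lemma 4.4.** *Suppose all vectors of $O$ have level at least $k\ge1$. Then the local monodromies on a general line $\ell\subset\Sigma$ satisfy*
$$\textstyle\sum_p\big(\operatorname{ind}(g_p)-(k-1)\operatorname{orb}(g_p)\big)\ge(k+2)|O| .$$

*Proof.* We may assume $O=Gs$. Let $C$ be the preimage of $\ell$ in $D/G_s$. Its normal bundle is $\mathcal O(1)^{m-1}$. By Theorem 4.1, $de_s$ takes values in $\Omega_\Sigma(1)$. On $\ell$, this bundle surjects onto $\mathcal O(-1)$ with trivial kernel.

So $\Lambda^kde_s$, restricted to $T_C\otimes\Lambda^{k-1}N_C$, yields sections of $K_C(-k)$. For general $\ell$ they are not all zero. At a point counted by $\operatorname{orb}$, the map $e_s$ is constant on the divisor through that point, so these sections vanish to order at least $k-1$. Now apply the Riemann–Hurwitz formula. ∎

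Put $J_s=\{s':\ker de_{s'}\supset\ker de_s\}$, at a general point. This subspace is stable under $G_s$.

**Lemma 4.5.** *If $k(s)=k<m$, then $q\ge k-\dim J_s$. If moreover $G$ has no reflections, and its elements with $d(g)=2$ have order at most three, then $q\ge3k/2-\dim J_s$.*

*Proof.* A general fiber of $e_s$ on $D/G_s$ is a $\mathbb P^{m-k}$, embedded linearly in $\Sigma$. Take a general line $\ell$ in it. It meets the preimage of the branch locus transversally at general points, with ramification indices $\nu_p$ and inertia elements $g_p$. Adjunction gives
$$\textstyle\sum(\nu_p-1)=(m+1)-(m-k+1)=k.$$
Also $\beta=\sum\nu_pd(g_p)$, and the local monodromies of $\mathbb W|_\ell$ are the $g_p^{\nu_p}$.

If $s'$ is invariant along $\ell$, then $e_{s'}$ is constant on $\ell$, so $s'\in J_s$. The map $V\to H^1(\ell,\mathbb W)$ is injective, because the intersection form pulls back to a nonzero multiple of the polarization. By (2.1) and (2.2),
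$$2q\ge\textstyle\sum_p\big(\nu_pd(g_p)-d(g_p^{\nu_p})\big)-2\dim J_s .$$
Each term is at least $2(\nu_p-1)$. Under the additional hypothesis it is at least $3(\nu_p-1)$. ∎

## 5. Vectors of level one

**Proposition 5.1.** *Every nonzero vector of $W$ has level at least two, and $q\ge1$.*

*Proof.* First suppose $q=0$. On a general plane in $\Sigma$, the system $H^1(\ell,\mathbb W)=V$ is constant. So the transform of $\mathbb W$ on this plane is supported on a curve. By inversion, some $s\ne0$ is invariant along a family of lines covering the plane. Then $e_s$ is constant on these lines, and $k(s)=1$. It therefore suffices to exclude level one.

Let $k(s)=1$, and let $C_0$ be the normalization of $e_s(D)$. Then $D/G_s$ is a family of hyperplanes of $\Sigma$ parametrized by $C_0$. This has two consequences.

* The transform of $\mathbb W|_\Sigma$ is supported on a curve. By (R2) it is a hyperplane section of $\mathcal F_n$. So $\mathcal F_n=IC(S,\mathbb L)$ for a nondegenerate surface $S$.
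* The preimage of a general line $\ell\subset\Sigma$ maps isomorphically to $C_0$. So $IH^1(\mathbb W|_\Sigma)\to H^1(\ell,\mathbb W)$ is onto, and $q=0$ by (R4) and Corollary 3.1.

Projecting $S$ to a plane, we see that $\mathbb L$ has finite monodromy, that $IH^1(\mathbb L)=0$, and that $IH^2(\mathbb L)$ is $T$ plus a Tate structure. For a general normalized hyperplane section $C$ of $S$, inversion gives $H^1(C,\mathbb L)=V$. By Lemma 2.3, $\mathbb L$ is nontrivial. Let $r$ be its rank.

*Case $r=1$.* Let $\tilde S$ be a resolution of the associated double cover. It carries an anti-invariant two-form $\omega$. The cover of $C$ is defined by a line bundle $M$, and $h^0(K_C+M)=n$. The residues of $\omega\,l/l_0$, where $l$ is linear and $l_0$ defines $C$, span this space. So the moving part of $|K_C+M|$ maps $C$ birationally.

A base point $p$ would give $M\sim p$ or $M\sim p-p'$. In either case $C$ is hyperelliptic and the moving part lies in $|K_C|$, which is impossible. So $\omega$ has no zeros on the preimage of $C$, which is nef and big. Hence $p_g(\tilde S)=1$, contrary to Lemma 2.3.

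*Case $r\ge2$.* If the dual of $S$ were a hypersurface, then $\mathbb V$ would have unipotent monodromy around it with $d(g)=r$, by (R1) and the Picard–Lefschetz formula. Theorem 2.1(2) excludes this. So $S$ is swept out by lines. Replace it by the corresponding ruled surface, with fiber $F$ and section $C$. Put $e=C^2\ge n-1$.

Let $\mathbb U$ be the variation $H^1(F,\mathbb L)$ on the base curve. Its $H^1$ contains $T$ and has $h^{2,0}=1$. So $\operatorname{rk}\mathbb U\ge4$ by Lemma 2.3. As $\mathbb L$ is irreducible, it has no invariants on $F$. Let $B$ be the branch divisor weighted by the $d(g)$. Then $BF\ge2r+4$.

If there is no negative section, then $C-\frac e2F$ is nef, and $BC\ge(r+2)e$. If there is one, it has degree $a<e/2$ and weight at most $r$. In that case
$$BC\ge ra+(r+4)(e-a)>(r+2)e.$$
By (2.1),
$$2n\ge(r+2)e-2r\ge4e-4\ge4n-8\ge2n .$$
Equality throughout requires a rational ruled surface with $e=3$ and no negative section. There is no such surface. ∎

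## 6. Root systems

**Lemma 6.1.** *$W$ is spanned by a simply laced root system $\Phi=\pm G\alpha$. If $G$ contains a reflection, we may arrange that it contains the Weyl group. Otherwise $\alpha$ lies in the plane of a rotation in $G$ of order three or four.*

*Proof.* Consider the lines tangent to the component given by Lemma 2.4. By the Thom–Sebastiani formula, the monodromy on the vanishing cycles is minus that of $\mathbb V$. So $G$ contains a reflection, or a rotation $g$ of a plane $\Pi$ of order three or four.

Fix an invariant lattice $\Lambda$. In the first case, let $\alpha\in\Lambda$ be a primitive vector reversed by the reflection.

In the second case, let $\alpha$ be a shortest vector of $\Lambda\cap\Pi=\mathbb Z[g]\alpha$, normalized to have square $2$. The projection of any $\alpha'\in G\alpha$ to $\Pi$ lies in $(1-g)^{-1}\mathbb Z[g]\alpha$. Its square is $0$, $\frac23$ or $2$ for order three, and $0$, $1$ or $2$ for order four. In each case $\langle\alpha,\alpha'\rangle\in\mathbb Z$, and the reflection of $\alpha'$ in $\alpha$ lies in $\pm\langle g\rangle\alpha'$. ∎

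Write $\Phi=\Phi_0^{\,l}$, with $\Phi_0$ irreducible of rank $r$ and Coxeter number $h$. Thus $\rho=lr$. We call the spans of the components *blocks*. Lemma 4.3(3), applied to the orbit of a general vector of a block, shows that every block $J$ has $k(J)=m$.

**Lemma 6.2.** *Either $\Phi_0$ is one of $D_4,E_6,E_7,E_8$, or $n=4$ and $\Phi_0=A_r$ with $r\ge2$.*

*Proof.* For $A_1$, and for $D_r$ with $r\ge5$, the group $G$ preserves an orthogonal frame up to signs. Its vectors have level $m\ge3$ by Lemma 4.3(3), and level at most two by Lemma 4.3(2). This is a contradiction.

Let $\Phi_0=A_r$, with $r\ge2$ and $m\ge4$. Let $\varepsilon_0,\dots,\varepsilon_r$ be the weights of the standard representation in a block, and write $e_i,a_i,\eta_i$ accordingly. They all have the same level $k$. By Lemma 4.3(2), $\Lambda^3de_i$ is independent of $i$.

If $k\ge3$, the $de_i$ have a common kernel, so $k=m\ge4$. They then differ by cube roots of unity, contrary to (4.1).

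Let $k=2$, and put $\eta=\sum\eta_i$ over the block. Lemma 4.3(1) gives
$$\eta_ia_i=c\,\zeta a_i+z,\qquad\eta\,a_i=c'\zeta a_i,$$
with $z$ independent of $i$. Contracting with $\mathbf a$ shows that $c>0$ and $c'\ge0$. The two relations imply $\eta z=c'\zeta z$. Since $\eta_i^2a_i=0$, we also have
$$\eta_iz=-c^2\zeta^2a_i-c\,\zeta z .$$
Summing over $i$ gives $(c'+(r+1)c)\,\zeta z=0$. So $\zeta z=0$, and then $\zeta^3a_i=0$. This again contradicts (4.1). ∎

**Lemma 6.3.** *Let $k$ be the level of the roots. Then $k\ge2m/3$ in each of these cases: $\Phi_0=E_r$ and $m\ge4$; $\Phi_0=D_4$ and $m\ge5$. If $\Phi_0=E_8$ and $m=3$, then $k=3$.*

*Proof.* The roots of $E_8$ form a spherical $7$-design, so no nonzero cubic vanishes on all of them. Applied to the minors of size three, this proves the last statement.

If $k\ge3$, Lemmas 4.3(3) and 4.2 give $3k/2\ge\min(2k-1,m)$, hence $k\ge2m/3$. It remains to exclude $k=2$. Consider the planes $(\ker de_\alpha)^\perp$ for the roots of one block. They span a space of dimension $m\ge4$.

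Suppose they meet pairwise. Then they contain a common line. If an $A_2$ subsystem had level three, its three kernels would be independent lines modulo their intersection, and this excludes a common line. So adjacent roots have equal kernels, and the block has level two. This is a contradiction.

Hence two roots span a subspace of level four. By Lemma 4.2 they are orthogonal. Write them as $\varepsilon_0\pm\varepsilon_1$ in a subsystem $D_5$, or in $D_4$ itself. The differential for $\varepsilon_0$ has rank four, and those for $\varepsilon_i\pm\varepsilon_j$ have rank two.

So the differentials for the $\varepsilon_i$ become $4\times4$ matrices $\gamma_i$, with $\gamma_0=1$, such that each $\gamma_i^{-1}\gamma_j$ with $i\ne j$ is an involution of trace zero. For $D_4$ this gives $m=4$. For $D_5$, the five $\gamma_i$ commute, and their diagonal forms are five orthogonal vectors in $\mathbb R^4$. This is impossible. ∎

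**Lemma 6.4.** *Let $O$ be a $G$-stable set of vectors of level at least $k$, each lying in a block. Let $O_1$ be its part in one block. Suppose that $\operatorname{ind}(g)\le|O_1|\,d(g)/\lambda$ for every automorphism $g$ of $\Phi_0$, where $0<\lambda\le r$. Then*
$$\beta\ge(2l-2)r+(kl+2)\lambda .$$

*Proof.* A cycle of $j$ blocks with return map $g'$ contributes $(j-1)r+d(g')$ to $d$, and $(j-1)|O_1|+\operatorname{ind}(g')$ to $\operatorname{ind}$. Let $b$ and $\beta'$ be the totals of the $j-1$ and of the $d(g')$ on a general line. Then $\beta=rb+\beta'$. The Riemann–Hurwitz formula gives $b\ge2l-2$, and Lemma 4.4 gives $b+\beta'/\lambda\ge(k+2)l$. ∎

We use the following facts from [C].

* An element $g$ of a Weyl group is a product of $d(g)$ reflections.
* In the simply laced case, if $d(g)\le3$, then $g$ is a Coxeter element of a parabolic subsystem, and it has $d(g)$ orbits on the roots of that subsystem.
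* $\operatorname{Aut}D_4=W(F_4)$, and $E_7,E_8$ have no automorphisms outside the Weyl group.
* An automorphism of $E_6$ outside the Weyl group with $d(g)\le3$ is either an involution with $d(g)\ge2$, or has order four and $d(g)=3$.

The function $\operatorname{ind}$ is subadditive, and a root reflection has index $2h-3$ on the $rh$ roots. So for $O=\Phi$ we may take $\lambda=rh/(2h-3)$. For $D_4,E_6,E_7,E_8$ this is $\frac83,\frac{24}7,\frac{42}{11},\frac{80}{19}$. For the $56$ minuscule weights of $E_7$ we may take $\lambda=\frac{14}3$.

**Proposition 6.5.** *We have $n=5$, $q=1$ and $\rho\in\{4,6,7,8\}$.*

*Proof.* In every other case we show that (3.2) gives $t\le21$. Recall that $\beta$ is even and that $\rho+2q=\beta-\rho-2n$.

*(a) $n=4$ and $\Phi_0=A_r$.* If $\rho\le13$, then $q\ge1$ suffices. Let $14\le\rho\le22$, and take $O=\{\pm\varepsilon_i\}$. A permutation $g$ has $\operatorname{ind}(g)=2d(g)$. The negative of a permutation has $\operatorname{ind}(g)\le2d(g)+2$ and $d(g)\ge(r-1)/2$. So Lemma 6.4 applies with $k=2$ and $\lambda=r-1$. It gives $\beta\ge3\rho-2$, and $(\rho+8)^2<30(2\rho-10)$ in this range.

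From now on $\Phi_0$ is $D_4$ or $E_r$.

*(b) $n\le5$ and $\rho\le8$.* Since $q\ge1$, (3.2) gives $t\le17$ unless $n=5$ and $q=1$.

*(c) The remaining cases with $l\ge2$.* Apply Lemma 6.4 to the roots. Take $k$ from Lemma 6.3 where it applies, and $k=2$ otherwise. For $E_7$ with $n=4$, use the minuscule weights instead, with $k=2$. Round $\beta$ up to an even integer. The largest bounds for $t$ that (3.2) gives in the range $lr\le8n-10$ are as follows.

| $n$ | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|
| $D_4$ | 14 | 20 | 13 | 20 | 20 | 15 |
| $E_6$ | 20 | 16 | 12 | 16 | 14 | 12 |
| $E_7$ | 16 | 16 | 12 | 16 | 14 | 10 |
| $E_8$ | 14 | 18 | 12 | 16 | 12 | 9 |

*(d) $n\ge6$ and $l=1$.* By Lemma 4.3(4), $\Phi=E_\rho$. It suffices to prove $q\ge n-4=m-3$, since (3.2) then gives
$$t\le\rho+8+\frac{64}{\rho+2n-8}<22 .$$

Suppose first that the roots have level $k=m$. Put $\gamma=18,29,55$ for $\rho=6,7,8$. Every automorphism of $\Phi$ satisfies
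$$\operatorname{ind}(g)-4\operatorname{orb}(g)\le\gamma\,d(g).$$
For $d(g)\le3$ this follows from the facts above. For $d(g)=4$ the order of $g$ is at most $12$, so $\operatorname{ind}(g)\le\frac{11}{12}|\Phi|\le4\gamma$. For $d(g)\ge5$ it follows from $|\Phi|\le5\gamma$. Lemma 4.4 now gives
$$\beta\ge(n+1)|\Phi|/\gamma>2\rho+4n-10,$$
and so $q\ge n-4$.

Now suppose $k<m$, so that $J=J_\alpha$ is a proper subspace. By Lemma 6.3 and $m\le8$, we have $k\ge m-2$. If $G$ contains the Weyl group, then $G_\alpha$ is irreducible on $\alpha^\perp$. Hence $\dim J=1$, and Lemma 4.5 gives $q\ge m-3$.

Otherwise $G$ has no reflections, and Lemma 4.5 gives $q\ge m-\dim J$. We show that $\dim J\le3$. Roots are counted up to sign, and triples of numbers refer to $\rho=6,7,8$.

The rotation of Lemma 6.1 has order three. Each root lies in the same number $a\ge1$ of conjugates of its plane. Of these planes, $a$ contain $\alpha$, and another $a(h-3)$ are not orthogonal to $\alpha$. This leaves $2a,5a,12a$ planes orthogonal to $\alpha$, and they cover at least $6,15,36$ roots. Their rotations preserve $J$, so each of these planes lies in $J$ or in $J^\perp$.

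Assume $\dim J\ge4$. Then $J^\perp$ contains at most $3,6,12$ roots. So $J$ contains a rotation plane $\Pi\perp\alpha$, and at least $3,9,24$ roots orthogonal to $\alpha$. Every root $\alpha'\in J$ has $J_{\alpha'}=J$. Hence the conjugates of $\Phi\cap J$ partition $\Phi$ into proper parabolic subsystems, each with a transitive automorphism group.

The size of these subsystems divides $36,63,120$. For $E_8$ the only candidate is $D_6$, which has just $13$ roots orthogonal to a given one. Two possibilities remain: three copies of $A_6$ in $E_7$, or six copies of $2A_2$ in $E_6$. In both, the rotation of $\Pi$ fixes at least two parts other than $\Phi\cap J$, and these must be orthogonal to $\Pi$. But $\Pi^\perp$ contains only $15$ roots in $E_7$ and only $6$ in $E_6$. This is a contradiction. ∎

## 7. The cubic fourfold

*Proof of Theorem C.* We have $n=5$ and $q=1$. We determine $\mathcal F_3,\mathcal F_4,\mathcal F_5$ in turn. By (R2), each is a projection of the next, modulo constants.

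*Step 1.* By (2.2) and Corollary 3.1, $\mathcal F_3=IC(\mathbb U)$ for a variation $\mathbb U$ of rank two and level one. Put $c=\dim IH^1(\mathbb U)$. On a general line, $H^1(\ell,\mathbb U)=W\oplus IH^1(\mathbb U)$, so $\delta(\mathbb U)=\rho+c+4$.

On a general plane $\Sigma'\subset\Sigma$, the transform of $\mathbb W$ is $\mathbb U$, and $IH^1(\mathbb W|_{\Sigma'})=V$. Proposition D gives
$$(\rho+10)(c+2)\le(\rho+2)^2.\tag{7.1}$$

By (R3) and weak Lefschetz, $IH^1(\mathbb U)=IH^2(\mathbb W|_{\Sigma'})$. This group is Tate. Indeed, let $\omega$ be a nonzero holomorphic two-form in it. Its residues $\operatorname{Res}(\omega\,l/l_0)$ on a line would give two independent holomorphic forms in the vanishing cohomology $\mathbb U_\ell$, which has only one. So the elliptic surface of $\mathbb U$ over a line is rational, and
$$\rho+c\le8.\tag{7.2}$$

*Step 2.* The sheaf $\mathcal F_4$ has full support. Otherwise it would be supported on a hypersurface of degree at least two, with generic stalks of odd weight. Then $\mathbb U$ would have rank at least four.

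Write $\mathcal F_4=IC(\mathbb F)$, and let $v$ be the rank of $\mathbb F$. By (R4), its stalks embed in $IH^1(\mathbb U)$. So $\mathbb F$ is Tate, it has finite monodromy, and $1\le v\le c$. Now (7.1) excludes $\rho=4$. Thus $\rho\ge6$, and $v\le2$ by (7.2).

Put $u=\dim IH^1(\mathbb F)$, so that $\delta(\mathbb F)=2v+2+u$. On a general plane the transform of $\mathbb F$ is $\mathbb U$. Proposition D gives
$$8(v+u)\le(\rho+2+c-v)(v+u)\le(v+2)^2 .$$
Hence $u=0$.

*Step 3.* By (R4), $\mathcal F_5$ does not have full support. So $\mathcal F_5=IC(Y,\mathbb L)$ for a hypersurface $Y$ of degree $e\ge2$. If $\mathbb L$ is trivial, then $v=e-1$. Otherwise $v=e\operatorname{rk}\mathbb L$. On a general plane section of $Y$, the group $H^1$ of $\mathbb L$ is a stalk of $\mathbb U$, of dimension two. There are therefore two possibilities: $Y$ is a cubic and $\mathbb L$ is trivial, or $Y$ is a quadric and $\mathbb L$ has order two.

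In the second case, let $S$ be the minimal resolution of the double cover of a general surface section. Its hyperplane class $H$ has square four and genus one. The surface is regular, because $\mathbb U$ has no constant part. So $K_S+H$ is effective and orthogonal to $H$, and minimality of the resolution gives $K_S=-H$. Thus $b_2(S)=6$. But $H^2(S)$ contains $W\oplus\mathbb QH$, of dimension at least seven. Hence $Y$ is a cubic.

*Step 4.* The general linear sections of $Y$ of dimensions $1,2,3,4$ contain $\mathbb U_\ell,W,V,T$ in their primitive intersection cohomology. Their middle intersection Betti numbers are therefore at least $2,7,10,23$. These are the values for smooth cubics.

Let $Z$ be a singular cubic of dimension $i$ with isolated singularities. Then $IH^i(Z)$ is the image of $H^i_c(Z_{\rm reg})\to H^i(Z_{\rm reg})$. This map factors through the classes on a nearby smooth cubic that are orthogonal to the vanishing cycles. So $IH^i(Z)$ is strictly smaller than in the smooth case. By induction on the dimension, all these sections are smooth, including $Y$.

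By inversion, $\mathbb V$ is the system of the groups $H^3(Y_b,\mathbb Q)$ of the hyperplane sections of $Y$, and $T\cong H^4(Y)_{\rm prim}$.

*Step 5.* The lattice $\Lambda=H^3(Y_b,\mathbb Z)$ is unimodular and is generated by one orbit of vanishing cycles. By the Picard–Lefschetz formula, $\Lambda/p$ is irreducible for every prime $p$. So every invariant lattice is a multiple of $\Lambda$. The abelian scheme of translations of $f$ is therefore the intermediate Jacobian family of $Y$. ∎

## 8. Hamiltonian flows and the birational type

*Proof of Theorem A.* Since $T$ is very general, so is $Y$. By [LSV], its intermediate Jacobian family has a Lagrangian compactification $\bar{\mathcal J}\to B=\mathbb P^5$ of type OG10.

Let $B^\circ$ be the locus where $Y_b$ has at most one node and $f^{-1}(b)$ contains a smooth point of $f$. By Theorem 2.1(2), its complement has codimension at least two. Over $B^\circ$, the smooth locus $\mathcal J$ of $\bar{\mathcal J}\to B$ is semiabelian and is the Néron model. Extend $\Lambda$ to $B$ by local invariants. The Hamiltonian flows give $\mathcal J=\Omega_B/\Lambda$ over $B^\circ$.

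The differences of étale local sections of $f$ extend to sections of $\mathcal J$. So $X$ is birational to a $\mathcal J$-torsor over $B^\circ$, of some finite order $N$. Its class comes from an element $\xi\in H^1(B^\circ,\Lambda/N)$.

We claim that $\xi$ comes from $H^4(Y,\mathbb Z)_{\rm prim}$. Let $L$ be a general line. By the Zariski–Lefschetz theorem, $\xi$ is determined by its restriction to $L$. Since $\Lambda$ has no coinvariants, $H^1(L,\Lambda/N)=H^1(L,\Lambda)/N$.

The base locus of the pencil $L$ is a cubic surface $S$. The Leray spectral sequence identifies $H^1(L,\Lambda)$ with $F^\perp/\mathbb ZF$ in
$$H^4(\mathrm{Bl}_SY,\mathbb Z)=H^4(Y,\mathbb Z)\oplus H^2(S,\mathbb Z),$$
where $F$ is the class of a hyperplane section of a fiber. Projection to $H^2(S,\mathbb Z)/\mathbb ZH=E_6^*$ gives an exact sequence
$$0\to H^4(Y,\mathbb Z)_{\rm prim}\to H^1(L,\Lambda)\to E_6^*\to0 .$$
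As $L$ varies, the monodromy acts by the reflections in the roots of $E_6$, and it fixes $\xi|_L$. So $\xi|_L$ pairs to zero modulo $N$ with every root. This proves the claim.

Let $a$ be a primitive class that lifts $\xi$. It restricts to zero in every $H^4(Y_b,\mathbb Q)$, since $T$ has no Tate quotient and every hyperplane section has a resolution with $h^{3,1}=0$. So $a/N$ defines a class in $H^1(B,\Lambda_{\mathbb Q})$, and hence a cocycle of closed one-forms $\tau\in H^1(B,\Omega_B)$.

Reglue $\bar{\mathcal J}$ by the time-one flows of these forms, and call the result $\bar{\mathcal J}^\tau$. It is a degenerate twistor deformation of $\bar{\mathcal J}$ [AR], and it is Kähler [SV]. So it is a hyperKähler manifold of type OG10.

Over $B^\circ$, its smooth locus is analytically isomorphic to the torsor above. Locally on $B^\circ$, this isomorphism is a translation composed with an algebraic trivialization. It therefore gives a bimeromorphic map to $X$ over $B^\circ$. Since $X$ is projective, Levi's theorem extends the map across codimension two. Thus $X$ is bimeromorphic to $\bar{\mathcal J}^\tau$, and the two are deformation equivalent by Huybrechts' theorem [H]. ∎

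Theorem B follows, since the Hilbert schemes of $n\ge2$ points on a K3 surface have $b_2=23$.

## 9. Further observations

For the cubic fourfold, all three applications of Proposition D are equalities. They read
$$32\cdot8=16^2,\qquad16\cdot4=8^2,\qquad8\cdot2=4^2 .$$
These numbers are the Milnor numbers of the cones over smooth cubics. So Proposition D may be viewed as a version, with coefficients, of Teissier's inequalities for sectional Milnor numbers.

The manifolds with $b_2=23$ are of $K3^{[n]}$ type for $n=2,3$ and $n\ge10$; see [FWZ2]. We expect the same for $4\le n\le9$, but have not proved it.

## References

[AR] A. Abasheva, V. Rogov, *Shafarevich–Tate groups of holomorphic Lagrangian fibrations*, arXiv:2112.10921.

[BS] T. Beckmann, J. Song, *Second Chern class and Fujiki constants of hyperkähler manifolds*, arXiv:2201.07767.

[Br] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).

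[C] R. Carter, *Conjugacy classes in the Weyl group*, Compositio Math. 25 (1972).

[DMS] Y. Dutta, D. Mattei, E. Shinder, *Twists of intermediate Jacobian fibrations*, preprint (2024).

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[FWWZ] Fu, Wang, Wang, Zheng, *A sharp bound for the second Betti number of hyperkähler sixfolds*, preprint (2026).

[FWZ1] J. Fu, S. Wang, Z. Zheng, *A linear bound for the second Betti number of hyperkähler manifolds*, arXiv:2611.39840.

[FWZ2] J. Fu, S. Wang, Z. Zheng, *The second Betti number of hyperkähler manifolds in high dimensions*, arXiv:2612.20935.

[G] D. Guan, *On the Betti numbers of irreducible compact hyperkähler manifolds of complex dimension four*, Math. Res. Lett. 8 (2001).

[HY] Y. Hu, S.-T. Yau, *HyperKähler manifolds and birational transformations*, Adv. Theor. Math. Phys. 6 (2002).

[H] D. Huybrechts, *The Kähler cone of a compact hyperkähler manifold*, Math. Ann. 326 (2003).

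[JS] *Report on the first Jane Street Math+AI Workshop*, arXiv:2612.50916.

[K] Vik. S. Kulikov, *On Chisini's conjecture*, Izv. Math. 63 (1999).

[LSV] R. Laza, G. Saccà, C. Voisin, *A hyper-Kähler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold*, Acta Math. 218 (2017).

[LL] E. Looijenga, V. Lunts, *A Lie algebra attached to a projective variety*, Invent. Math. 129 (1997).

[Mk] E. Markman, *Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type*, in Algebraic and Complex Geometry, Springer (2014).

[Ma] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005).

[OA] OpenAI, *The strong hyperkähler SYZ conjecture* and *Projective-space bases of Lagrangian fibrations*, preprints (2026).

[SV] A. Soldatenkov, M. Verbitsky, *Hermitian-symplectic and Kähler structures on degenerate twistor deformations*, preprint (2024).
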